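\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newenvironment{claimproof}{\begin{proof}[Proof of the claim]\renewcommand{\qedsymbol}{$\lhd$}}{\end{proof}}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Exp}{\mathsf{E}}
\newcommand{\NP}{\ensuremath{\mathsf{NP}}}
\newcommand{\col}[1]{\textnormal{#1-\textsc{Coloring}}}
\newcommand{\lcol}[1]{\textnormal{\textsc{List} #1-\textsc{Coloring}}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
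\renewcommand{\geq}{\geqslant}

\title{3-coloring diameter-2 graphs in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the \col{3} problem in graphs of diameter 2 and 3.
For $n$-vertex graphs of diameter 2, the fastest algorithm known so far, given by D\k{e}bski, Piecyk, and Rz\k{a}\.zewski in 2021, takes time $2^{\Oh(n^{1/3}\log^2 n)}$. It has been a long-standing question whether polynomial time suffices.

We answer this question by giving a deterministic polynomial-time algorithm. It follows from a structural result: for every diameter-2 graph one can efficiently list polynomially many vertex sets so that each proper 3-coloring has a color class on the list. Hence the list, weighted, and counting versions of the problem are polynomial-time solvable as well.

For diameter-3 graphs we obtain the running time $2^{\Oh(\sqrt n\log^3 n)}$. Under the Exponential Time Hypothesis this is optimal up to the polylogarithmic factor in the exponent.
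\end{abstract}

\section{Introduction}

Bounding the diameter of the input graph rarely makes a hard problem easy. Adding one universal vertex brings the diameter of any graph down to at most 2 and raises its chromatic number by exactly one. So for every $k\geq 4$ the \col{$k$} problem is \NP-hard in diameter-2 graphs. For $k=3$ this construction gives nothing, and the complexity depends on the diameter in a more delicate way.

Mertzios and Spirakis~\cite{MS} proved that \col{3} is \NP-hard in diameter-3 graphs. For $n$-vertex diameter-2 graphs they gave an algorithm with running time $2^{\Oh(\sqrt{n\log n})}$. It tries all colorings of a small dominating set. Each attempt leaves at most two colors available at every vertex, and such instances reduce to 2-\textsc{Sat}~\cite{Edwards}. The method also handles \lcol{3}, in which the color of each vertex $v$ must come from a prescribed list $L(v)\subseteq\{1,2,3\}$. The bound was later improved as follows.

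\begin{theorem}[D\k{e}bski, Piecyk, Rz\k{a}\.zewski~\cite{DPR}]\label{thm:dpr}
There is an algorithm with running time $2^{\Oh(n^{1/3}\log^2 n)}$ for \lcol{3} in $n$-vertex graphs of diameter 2.
\end{theorem}

The gain comes from a second step of propagation. Two vertices with different colors determine the color of each of their common neighbors, so a small precolored set can determine a much larger one.

To our knowledge, Theorem~\ref{thm:dpr} has remained the best bound for general diameter-2 graphs; see the recent account in~\cite{Murakami}. Groenland, Koerts, and Spirkl~\cite[Problem~1]{GKS} asked whether at least quasi-polynomial time can be reached. Polynomial-time algorithms are known when certain cycles are forbidden, as induced subgraphs~\cite{KS,MPS} or as subgraphs~\cite{Murakami}. Piecyk~\cite{Piecyk} showed that for $k\geq 2$ the existence of a homomorphism to the cycle $C_{2k+1}$ can be decided in polynomial time in graphs of diameter $k+1$. The missing case $k=1$ is exactly our problem.

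There is also a gap for diameter 3. The reduction of Mertzios and Spirakis~\cite{MS} excludes the running time $2^{o(\sqrt n)}$ under the Exponential Time Hypothesis (ETH). The upper bound $2^{\Oh((n\log n)^{2/3})}$ was proved in~\cite{DPR}, and it was lowered in~\cite{GKS} to $2^{\Oh(n^{2/3-\epsilon})}$ for every $\epsilon<1/33$. For diameter 4 the ETH rules out subexponential time altogether (see~\cite{DPR,MS}).

\paragraph*{Our results.}
We begin in Section~\ref{sec:diam3} by showing that $1/2$ is the right exponent for diameter 3, assuming the ETH.

\begin{theorem}\label{thm:diam3}
There is a deterministic algorithm with running time $2^{\Oh(\sqrt n\log^3 n)}$ for \lcol{3} in $n$-vertex graphs of diameter at most 3.
\end{theorem}

Call a vertex set free if every assignment of colors to it extends to a proper coloring of its closed neighborhood. We prove that in a diameter-3 graph all free sets have size $\Oh(\sqrt n\log n)$, and we use the number of free sets as the measure in a branching algorithm. This measure is borrowed from learning theory. Alon, Hanneke, Holzman, and Moran~\cite{AHHM} count shattered sets in the same way to disambiguate partial concept classes, and a version for more than two labels appears in~\cite{HMPSW}. Our contribution here is the bound on free sets.

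\smallskip
Our main result, proved in Section~\ref{sec:diam2}, settles the case of diameter 2.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm with running time $\Oh(n^{12})$ for \lcol{3} in $n$-vertex graphs of diameter at most 2.
\end{theorem}

This completes the classification of \col{$k$} in graphs of diameter at most $d$. The problem is polynomial-time solvable if $k\leq 2$, $d\leq 1$, or $(k,d)=(3,2)$, and it is \NP-complete otherwise.

A diameter-2 graph can have exponentially many 3-colorings, as a star shows. We prove that this happens for one reason only: after a color class is fixed, the components of the remaining bipartite graph can be colored independently. Theorem~\ref{thm:main} is a direct consequence.

\begin{theorem}\label{thm:structure}
Given an $n$-vertex graph $G$ of diameter at most 2, one can compute in time $\Oh(n^{12})$ a family $\cA$ of $\Oh(n^{10})$ vertex sets such that every proper 3-coloring of $G$ has a color class in $\cA$.
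\end{theorem}

Here is the idea of the proof. We fix the colors of some vertices and regard each vertex as a function on the unknown set $\Omega$ of all proper extensions. Taking a common neighbor is then a logical gate, whose output differs from both inputs. Adjacent vertices need not have a common neighbor, but a branching with polynomially many outcomes makes all the gates we need available, except in branches that can be solved directly.

With these gates we construct \emph{switches}: two-valued functions on $\Omega$ that can be displayed on a vertex using any pair of colors. Consider an event of the form ``$v$ has color $c$'', where $v$ takes at most two colors. A gadget with five gates writes the intersection of this event with a value of a switch as a union of two events of the same form. Since there are at most $3n$ such events, any number of switches jointly take at most $3n$ values on $\Omega$. Finally, we find $\Oh(n^2)$ switches whose values determine a whole color class.

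\smallskip
In Section~\ref{sec:ext} we deduce polynomial-time algorithms for the weighted and counting variants in diameter-2 graphs. These include \textsc{Independent Odd Cycle Transversal}, an extension left open in~\cite{DPR}.

\section{Preliminaries}

Throughout, $G$ is a connected simple graph with vertex set $V$ and $n\geq 2$ vertices. We write $[k]=\{1,\dots,k\}$. The colors are the elements of $[3]$, and arithmetic on colors is modulo~3. The set of neighbors of a vertex $v$ is $N(v)$, and $N[v]=N(v)\cup\{v\}$. For $X\subseteq V$ we put $N(X)=\bigcup_{v\in X}N(v)$ and $N[X]=N(X)\cup X$. Note that $N(X)$ may intersect $X$.

A \emph{coloring} always means a proper 3-coloring of $G$, with no reference to lists. A \emph{precoloring} is any map $\psi\colon D\to[3]$ with $D\subseteq V$, and $\Omega(\psi)$ is the set of colorings that extend $\psi$. A family of subsets of $V$ \emph{captures} a coloring $\phi$ if it contains $\phi^{-1}(i)$ for some $i\in[3]$.

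The only outside result we need is the following one, and only for diameter 3.

\begin{theorem}[Edwards~\cite{Edwards}]\label{thm:edwards}
Instances of \lcol{3} in which all lists have at most two elements can be solved in polynomial time.
\end{theorem}

\paragraph*{Refuting guesses.}
Suppose that we have a few guesses about the colors on a set $X$, and that each vertex of $X$ has only two possible colors. The next observation lets us assume, at a small cost, that either some guess is correct or all of them are already contradicted by precolored vertices.

\begin{proposition}\label{prop:prefix}
Let each vertex of a set $X\subseteq V$ have a list of exactly two colors. Let $\cG$ be a set of $M\geq 1$ maps $X\to[3]$ that respect the lists. In time $\Oh(M^2n^2)$ one can compute a set $\cP$ of at most $Mn$ list-respecting precolorings of subsets of $X$ such that
\begin{enumerate}[(a)]
\item for all $\pi\in\cP$ and $\rho\in\cG$ there is a vertex $x$ in the domain of $\pi$ with $\pi(x)\neq\rho(x)$, and
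\item every list-respecting map $X\to[3]$ belongs to $\cG$ or extends a member of $\cP$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $X=\{x_1,\dots,x_\ell\}$. For $\rho\in\cG$ and $r\in[\ell]$, let $\pi_{\rho,r}$ be the precoloring of $\{x_1,\dots,x_r\}$ that agrees with $\rho$ on $x_1,\dots,x_{r-1}$ and gives $x_r$ the color of its list other than $\rho(x_r)$. Let $\cP$ consist of those $\pi_{\rho,r}$ that satisfy (a). Each candidate is tested in time $\Oh(Mn)$.

For (b), take a list-respecting map $\tau\notin\cG$. Choose $\rho\in\cG$ whose first disagreement with $\tau$ comes as late as possible, say at $x_r$. Then $\tau$ extends $\pi_{\rho,r}$. Every member of $\cG$ disagrees with $\tau$ on one of $x_1,\dots,x_r$, so $\pi_{\rho,r}\in\cP$.
\end{proof}

\section{Coloring graphs of diameter 3}\label{sec:diam3}

This section contains the proof of Theorem~\ref{thm:diam3}. The later sections do not depend on it.

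A precoloring $\psi$ with domain $D$ is \emph{admissible} if it extends to a proper 3-coloring of $G[N[D]]$. Each vertex of $N[D]$ is precolored or has a precolored neighbor, so admissibility can be tested in polynomial time by Theorem~\ref{thm:edwards}. A set $S\subseteq V\setminus D$ is \emph{free for $\psi$} if $\psi\cup\sigma$ is admissible for every map $\sigma\colon S\to[3]$. Restrictions of admissible precolorings are admissible. Hence a set that is free for $\psi$ is free for every restriction of $\psi$, including the empty precoloring.

\begin{lemma}\label{lem:free}
If $G$ has diameter at most 3 and $S$ is free for the empty precoloring, then $|S|=\Oh(\sqrt n\log n)$.
\end{lemma}

\begin{proof}
The set $S$ is independent, since all its vertices may get the same color. No vertex has three neighbors in $S$, since these may get three different colors. So at most $n$ pairs of vertices of $S$ have a common neighbor, and all other pairs are at distance exactly 3.

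Define an auxiliary graph $F$ on the vertex set $\{(s,a): s\in S,\ a\in N(s)\}$, which has size at most $2n$. For each pair $\{s,t\}\subseteq S$ at distance 3, choose one path $s,a,b,t$ in $G$ and join $(s,a)$ to $(t,b)$. Thus distinct edges of $F$ come from distinct pairs $\{s,t\}$. The number $m$ of edges of $F$ is at least $\binom{|S|}{2}-n$, so it suffices to prove that $m=\Oh(n\log^2n)$.

For every $\sigma\colon S\to[3]$ fix a proper extension $\phi_\sigma$ to $G[N[S]]$. Now choose $\sigma$ uniformly at random. For a vertex $p=(s,a)$ of $F$ and for $t\in S$, define integers $\epsilon_p\in\{-1,1\}$ and $\chi_{st}\in\{-1,0,1\}$ by
\[
\epsilon_p\equiv\phi_\sigma(a)-\sigma(s),\qquad \chi_{st}\equiv\sigma(t)-\sigma(s)\pmod 3 .
\]
If $p=(s,a)$ and $q=(t,b)$ are adjacent in $F$, then $\phi_\sigma(a)\neq\phi_\sigma(b)$, that is,
\begin{equation}\label{eq:edge}
\epsilon_p-\epsilon_q\not\equiv\chi_{st}\pmod 3 .
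\end{equation}
Call the edge $pq$ \emph{bad} if $\sigma(s)\neq\sigma(t)$ and $\epsilon_p\neq\epsilon_q$.

\begin{claim}\label{cl:fewbad}
The expected number of bad edges is at most $\sqrt{nm}$.
\end{claim}

\begin{claimproof}
If $pq$ is bad, then $\epsilon_p-\epsilon_q=\pm2\chi_{st}$, and \eqref{eq:edge} excludes the minus sign. Therefore
\[
\tfrac12\chi_{st}(\epsilon_p-\epsilon_q)=\tfrac12(\epsilon_p\chi_{st}+\epsilon_q\chi_{ts})
\]
equals 1 if $pq$ is bad, and it equals 0 otherwise. For $p=(s,a)$, let $T_p$ be the sum of $\chi_{st}$ over all neighbors $(t,b)$ of $p$ in $F$. The number of bad edges is $\frac12\sum_p\epsilon_pT_p\leq\frac12\sum_p|T_p|$.

The vertices $t$ occurring in $T_p$ are distinct and differ from $s$. Conditioned on $\sigma(s)$, the summands of $T_p$ are thus independent and uniform on $\{-1,0,1\}$. This gives $\Exp[T_p^2]\leq\deg_F(p)$. By the Cauchy--Schwarz inequality,
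\[
\frac12\sum_p\Exp|T_p|\leq\frac12\sum_p\sqrt{\deg_F(p)}\leq\frac12\sqrt{2n\cdot 2m}=\sqrt{nm}.\qedhere
\]
\end{claimproof}

\begin{claim}\label{cl:cycle}
Each cycle of $F$ contains a bad edge with probability at least $1/9$.
\end{claim}

\begin{claimproof}
Let $R$ be the number of edges of the cycle whose pair $\{s,t\}$ satisfies $\sigma(s)=\sigma(t)$. By \eqref{eq:edge}, an edge $pq$ that is not bad has $\epsilon_p\neq\epsilon_q$ exactly when $\sigma(s)=\sigma(t)$. The sign changes an even number of times around the cycle. So if $R$ is odd, then some edge of the cycle is bad.

Fix the pair $\{s,t\}$ of one edge of the cycle, and condition on $\sigma$ outside $\{s,t\}$. No other edge comes from this pair, so for some integer-valued functions $R_1,R_2$ we have
\[
R=\mathbf 1_{\sigma(s)=\sigma(t)}+R_1(\sigma(s))+R_2(\sigma(t)).
\]
The sum of this expression over the four values $(\sigma(s),\sigma(t))\in\{1,2\}\times\{1,3\}$ is odd. Hence $R$ is odd for at least one of the nine equally likely values of $(\sigma(s),\sigma(t))$.
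\end{claimproof}

We may assume that $m\geq 8n$. By Claim~\ref{cl:fewbad}, there are at least $m/2\geq 4n$ edges each of which is bad with probability at most $2\sqrt{n/m}$. They form a graph on at most $2n$ vertices. Repeatedly deleting vertices of degree at most 2 from it leaves a nonempty graph of minimum degree at least 3, and breadth-first search in that graph finds a cycle of length $\Oh(\log n)$. Claim~\ref{cl:cycle} and the union bound give $1/9\leq\Oh(\log n)\cdot\sqrt{n/m}$. Thus $m=\Oh(n\log^2 n)$.
\end{proof}

We now combine Lemma~\ref{lem:free} with the counting argument of~\cite{AHHM,HMPSW}.

\begin{proof}[Proof of Theorem~\ref{thm:diam3}]
Let $(G,L)$ be the instance, and let $d=\Oh(\sqrt n\log n)$ be the bound from Lemma~\ref{lem:free}. For a precoloring $\psi$ with domain $D$, let $\mu(\psi)$ be the number of sets that are free for $\psi$. Then $\mu(\psi)\leq(n+1)^d$, and $\mu(\psi)$ can be computed in time $n^{\Oh(d)}$. If $\mu(\psi)=0$, then even the empty set is not free, so $\Omega(\psi)=\emptyset$.

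For $v\notin D$ and $c\in[3]$, let $\psi_{v,c}$ be the extension of $\psi$ that gives $v$ the color $c$. We claim that
\begin{equation}\label{eq:measure}
\mu(\psi_{v,1})+\mu(\psi_{v,2})+\mu(\psi_{v,3})\leq 2\mu(\psi).
\end{equation}
Indeed, every set $S$ counted on the left avoids $v$ and is free for $\psi$, so it contributes 2 to the right side. If $S$ is counted three times, then $S\cup\{v\}$ is also free for $\psi$, and this set pays for the third occurrence.

The following recursive procedure decides whether some coloring in $\Omega(\psi)$ respects $L$. If $\mu(\psi)=0$, it rejects. Otherwise it uses \eqref{eq:measure} to pick, for each $v\notin D$, a color $c_v$ with $\mu(\psi_{v,c_v})\leq\frac23\mu(\psi)$. Then it does the following.
\begin{enumerate}
\item It applies Theorem~\ref{thm:edwards} to the lists $L(v)\cap\{\psi(v)\}$ for $v\in D$ and $L(v)\setminus\{c_v\}$ for $v\notin D$.
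\item It calls itself on $\psi_{v,c_v}$ for every $v\notin D$.
\end{enumerate}
The procedure accepts if one of these steps succeeds. This is correct, since a solution either avoids $c_v$ at every $v\notin D$ or extends some $\psi_{v,c_v}$.

We start from the empty precoloring. The recursion has depth $\Oh(d\log n)$ and each call has at most $n$ children. The total time is therefore $n^{\Oh(d\log n)}=2^{\Oh(\sqrt n\log^3n)}$.
\end{proof}

\section{Coloring graphs of diameter 2}\label{sec:diam2}

We turn to Theorems~\ref{thm:main} and~\ref{thm:structure}. In this section $G$ has diameter at most 2. So any two nonadjacent vertices, equal or not, have a common neighbor.

We first deal with the case in which a whole neighborhood is precolored. For the decision problem this case follows from Theorem~\ref{thm:edwards}, as observed in~\cite{MS}, but we need to find a color class.

\begin{lemma}\label{lem:nbhd}
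Let $t\in V$, and let $\psi$ be a precoloring of $N[t]$ that does not use the color $\psi(t)$ on $N(t)$. In time $\Oh(n^4)$ one can compute a family of $\Oh(n^2)$ sets that captures every coloring in $\Omega(\psi)$.
\end{lemma}

\begin{proof}
By symmetry assume that $\psi(t)=3$. Let $X=\psi^{-1}(1)\cup N(\psi^{-1}(2))$ and $Y=V\setminus X$. Each vertex of $Y$ is precolored 2 or 3, or has a neighbor precolored 1. So every $\phi\in\Omega(\psi)$ maps $X$ to $\{1,3\}$ and $Y$ to $\{2,3\}$. If $Y=\emptyset$, then $\phi^{-1}(2)=\emptyset$ and we return $\{\emptyset\}$. Assume that $Y\neq\emptyset$.

For $x\in X$ and $y\in Y$ define
\[
(p_{xy},q_{xy})=
\begin{cases}
(3,3)&\text{if $x$ and $y$ are adjacent,}\\
(1,3)&\text{if they are nonadjacent and have a common neighbor in $X$,}\\
(3,2)&\text{otherwise.}
\end{cases}
\]
In the last case $x$ and $y$ have a common neighbor in $Y$. Thus in all three cases no $\phi\in\Omega(\psi)$ satisfies $(\phi(x),\phi(y))=(p_{xy},q_{xy})$.

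For $y\in Y$, let $\rho_y\colon X\to\{1,3\}$ be the unique map with $\rho_y(x)\neq p_{xy}$ for all $x\in X$. Apply Proposition~\ref{prop:prefix} to $\cG=\{\rho_y:y\in Y\}$, with all lists equal to $\{1,3\}$. We get a set $\cP$ of at most $n^2$ precolorings.

Let $\phi\in\Omega(\psi)$. If $\phi|_X=\rho_y$ for some $y$, then $\phi^{-1}(1)=\rho_y^{-1}(1)$. Otherwise $\phi$ extends some $\pi\in\cP$. Then for each $y\in Y$ we can find a vertex $x$ with $\pi(x)=p_{xy}$, and $\phi(y)$ must be the element of $\{2,3\}\setminus\{q_{xy}\}$. In this way $\phi^{-1}(2)$ is computed from $\pi$ in time $\Oh(n^2)$. We return one set for each member of $\cG$ and one for each member of $\cP$.
\end{proof}

By a \emph{test set} we mean a set of one of the forms
\[
N(b)\qquad\text{or}\qquad H(b,f):=N(b)\cup N\bigl(N(b)\cap N(f)\bigr),\qquad\text{where } b,f\in V .
\]
There are $\Oh(n^2)$ test sets. (The sets $N(N(b)\cap N(f))$ also appear in the branching rule B3 of~\cite{DPR}, where their size is what matters.) Let $\psi$ be a precoloring and let $S_i=\psi^{-1}(i)$. We call $\psi$ \emph{rich} if $S_1,S_2,S_3$ are nonempty and every test set that contains one of them intersects all three. The next lemma is the heart of the proof.

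\begin{lemma}\label{lem:rich}
Given a rich precoloring $\psi$, in time $\Oh(n^3)$ one can compute a family of at most $3n$ sets that captures every coloring in $\Omega(\psi)$.
\end{lemma}

We comment on how the proof should be read. The algorithm does not know $\Omega(\psi)$ and never tests a statement about it. It only moves between vertices of $G$ by fixed rules. Each property of the vertices it reaches, such as never having color 3, holds for all of $\Omega(\psi)$ by construction. Richness is used once, in Claim~\ref{cl:gate}, to find a substitute for a common neighbor of two vertices that may be adjacent.

\begin{proof}[Proof of Lemma~\ref{lem:rich}]
Write $\Omega=\Omega(\psi)$ and $S_i=\psi^{-1}(i)$, and fix a vertex $t_i\in S_i$ for each $i\in[3]$. If $\Omega=\emptyset$, then every output is correct, so we prove correctness assuming that $\Omega\neq\emptyset$. Should a search for a vertex fail, the algorithm stops and returns the empty family. The bounds on the time and on the size of the output hold in either case.

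We say that a vertex $v$ \emph{misses} a color $i$ if $\phi(v)\neq i$ for all $\phi\in\Omega$. For example, all vertices of $N(S_i)$ miss $i$.

\begin{claim}\label{cl:gate}
In time $\Oh(n^3)$ one can compute vertices $f*_ig$, for all $f,g\in V$ and $i\in[3]$, with the following property. If $g$ misses $i$, then
\[
\phi(f*_ig)\notin\{\phi(f),\phi(g)\}\qquad\text{for all }\phi\in\Omega .
\]
\end{claim}

\begin{claimproof}
We first show that
\begin{equation}\label{eq:nbr}
N(v)\cap N(S_j)\neq\emptyset\qquad\text{for all } v\in V\text{ and } j\in[3].
\end{equation}
If $S_j\subseteq N(v)$, then by richness $v$ has precolored neighbors of all three colors, which contradicts $\Omega\neq\emptyset$. So some $s\in S_j$ is not adjacent to $v$. A common neighbor of $s$ and $v$ proves \eqref{eq:nbr}.

By symmetry let $i=3$, and suppose that $g$ misses 3. Using \eqref{eq:nbr}, pick $b\in N(g)\cap N(S_3)$. Then $\{\phi(g),\phi(b)\}=\{1,2\}$ for all $\phi\in\Omega$. We define $f*_3g$ according to the first case below that applies.

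\smallskip\noindent
\emph{Case 1: $b$ has a neighbor in $S_j$ for some $j\in\{1,2\}$.}
Then $b$ misses $j$, so $\phi(g)=j$ for all $\phi\in\Omega$. We take any vertex of $N(f)\cap N(S_j)$, which exists by \eqref{eq:nbr}.

\smallskip\noindent
\emph{Case 2: some $g'\in N(b)\cap N(S_3)$ is not adjacent to $f$.}
The vertex $g'$ misses 3 and is adjacent to $b$, so $\phi(g')=\phi(g)$ for all $\phi\in\Omega$. We take a common neighbor of $f$ and $g'$.

\smallskip\noindent
\emph{Case 3: neither of the above holds.}
Let $W=N(b)\cap N(f)$. Each $s\in S_3\setminus N(b)$ has a common neighbor with $b$. This neighbor lies in $N(b)\cap N(S_3)$, and hence in $W$, because Case~2 does not apply. Thus $S_3\subseteq N(b)\cup N(W)=H(b,f)$. By richness, $H(b,f)$ intersects $S_1$ and $S_2$. Since Case~1 does not apply, it follows that $N(W)$ intersects both $S_1$ and $S_2$.

Suppose that $\phi(f)=3$ for some $\phi\in\Omega$, and let $j=\phi(g)\in\{1,2\}$. All vertices of $W$ are adjacent to $b$ and $f$, so they all have color $j$. But one of them has a neighbor in $S_j$, a contradiction. Hence both $f$ and $g$ miss 3, and we take the vertex $t_3$.

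\smallskip
The choices above depend only on $G$ and $\psi$, so they can be made for every triple $(f,g,i)$, whether or not $g$ misses $i$. Once the sets $N(S_j)$ are known, each triple takes time $\Oh(n)$.
\end{claimproof}

From now on we use this operation only when we know a color $i$ that $g$ misses, and we write $f*g$ for $f*_ig$. If $g=t_j$, then either color $i\neq j$ will do. Each use is a table lookup. Note that $f*t_j$ misses $j$, and that $\phi(f*g)$ is the third color whenever $\phi(f)\neq\phi(g)$.

A vertex $v$ that misses $i$ defines a function $\beta\colon\Omega\to\{-1,1\}$ by the rule $\phi(v)\equiv i+\beta(\phi)\pmod 3$. We call $\beta$ a \emph{bit of type $i$} and say that $v$ \emph{represents} it. The algorithm stores the bit as the pair $(v,i)$. The vertex $v*t_i$ misses $i$ and always differs in color from $v$, so it represents $-\beta$ as a bit of type $i$.

A \emph{switch} is a function $\Omega\to\{-1,1\}$ that is a bit of all three types. It is stored as three representing vertices. We say that $\gamma$ lies \emph{between} $\alpha$ and $\beta$ if $\gamma(\phi)\in\{\alpha(\phi),\beta(\phi)\}$ for all $\phi\in\Omega$. The following claim provides a supply of switches.

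\begin{claim}\label{cl:switch}
Given bits $\alpha$ and $\beta$ of different types, in time $\Oh(n)$ one can compute a switch that lies between them.
\end{claim}

\begin{claimproof}
Let $a$ and $b$ represent $\alpha$ and $\beta$, with types $i$ and $j$, and let $k$ be the third color. The vertex
\[
c=\bigl((a*b)*t_k\bigr)*t_k
\]
misses $k$, so it represents a bit of type $k$. Suppose that $\alpha(\phi)=\beta(\phi)=\epsilon$. Then $a$ and $b$ have the distinct colors $i+\epsilon$ and $j+\epsilon$. Consequently $a*b$ has color $k+\epsilon$, the vertex $(a*b)*t_k$ has color $k-\epsilon$, and $c$ has color $k+\epsilon$. So the bit represented by $c$ lies between $\alpha$ and $\beta$.

We iterate this step. Put $\beta_0=\alpha$ and $\beta_1=\beta$, and let $\beta_{r+2}$ be the bit obtained from $\beta_r$ and $\beta_{r+1}$. The types are $i,j,k,i,j,k,\dots$, and by induction all these bits lie between $\alpha$ and $\beta$.

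Fix $\phi\in\Omega$. If $\beta_{r+2}(\phi)\neq\beta_r(\phi)$, then $\beta_{r+2}(\phi)=\beta_{r+1}(\phi)$, and all later terms have this value too. Hence the sequence $\beta_0(\phi),\beta_2(\phi),\beta_4(\phi),\dots$ changes its value at most once.

The $n+1$ bits $\beta_0,\beta_6,\dots,\beta_{6n}$ all have type $i$. Two of them, say $\beta_{6p}$ and $\beta_{6q}$ with $p<q$, are represented by the same vertex, so they are equal as functions. By the previous paragraph, for no $\phi$ does the even-indexed sequence change between the positions $6p$ and $6q$. In particular,
\[
\beta_{6p}=\beta_{6p+2}=\beta_{6p+4}.
\]
These bits have types $i$, $k$, and $j$, so together they form the required switch.
\end{claimproof}

For $v\in V$ and $c\in[3]$, let $[v=c]$ denote the set $\{\phi\in\Omega:\phi(v)=c\}$. A \emph{simple event} is a set $[v=c]$ where $v$ misses some color other than $c$. It is stored as the pair $(v,c)$ together with such a missed color. We show next that switches cut simple events into simple events.

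\begin{claim}\label{cl:cut}
Let $E$ be a simple event, let $\gamma$ be a switch, and let $Z=\gamma^{-1}(\epsilon)$ for some $\epsilon\in\{-1,1\}$. In constant time one can compute two simple events whose union is $E\cap Z$.
\end{claim}

\begin{claimproof}
For any two distinct colors $i,j$ there is a vertex $z_{ij}$ that has color $i$ in all colorings from $Z$ and color $j$ in all colorings from $\Omega\setminus Z$. Indeed, if $k$ is the third color, we take the vertex representing either $\gamma$ or $-\gamma$ as a bit of type $k$. In particular, $z_{ij}$ misses $k$.

The rest of the argument uses only these six vertices and Claim~\ref{cl:gate}. So we may rename the colors and assume that $E=[a=1]$, where $a$ misses 3. We define five vertices $u,w,y_1,w',y_2$ as in the table below. The table lists their possible colors under $\phi\in\Omega$, and each row follows from the preceding ones by Claim~\ref{cl:gate}. If $\phi\in E\cap Z$, then $\phi(u)\in\{2,3\}$, and the two possibilities have separate columns.
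\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{l|cc|ccc}
 & \multicolumn{2}{c|}{E\cap Z} & Z\setminus E & E\setminus Z & \Omega\setminus(E\cup Z)\\ \hline
a & 1 & 1 & 2 & 1 & 2\\
u=a*z_{13} & 3 & 2 & 3 & 2 & 1\\
w=u*a & 2 & 3 & 1 & 3 & 3\\
y_1=w*z_{31} & 1 & 1\text{ or }2 & 2 & 2 & 2\\
w'=w*z_{21} & 1\text{ or }3 & 1 & 3 & 2 & 2\\
y_2=w'*z_{23} & 1\text{ or }3 & 3 & 1 & 1 & 1
\end{array}
\]
We read off that $y_1$ misses 3, that $y_2$ misses 2, and that $E\cap Z=[y_1=1]\cup[y_2=3]$.
\end{claimproof}

Repeated cutting may seem to produce exponentially many events. However, there are only $3n$ pairs $(v,c)$.

\begin{claim}\label{cl:patterns}
Given switches $\gamma_1,\dots,\gamma_m$, in time $\Oh(mn)$ one can compute a set of at most $3n$ vectors that contains $(\gamma_1(\phi),\dots,\gamma_m(\phi))$ for every $\phi\in\Omega$.
\end{claim}

\begin{claimproof}
For $r=0,1,\dots,m$ we compute at most $3n$ records $(E,\mathbf s)$, where $E$ is a simple event and $\mathbf s\in\{-1,1\}^r$, such that
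\begin{enumerate}[(i)]
\item the events of the records cover $\Omega$, and
\item for each record $(E,\mathbf s)$ and each $\phi\in E$ we have $(\gamma_1(\phi),\dots,\gamma_r(\phi))=\mathbf s$.
\end{enumerate}
The events may overlap, and they may be empty. For $r=0$ we take the single event $[t_1=1]=\Omega$ with the empty vector.

To pass from $r$ to $r+1$, consider each record $(E,\mathbf s)$ and each $\epsilon\in\{-1,1\}$. Use Claim~\ref{cl:cut} to write $E\cap\gamma_{r+1}^{-1}(\epsilon)=E_1\cup E_2$, and create the new records $(E_1,(\mathbf s,\epsilon))$ and $(E_2,(\mathbf s,\epsilon))$. The new records satisfy (i) and (ii). Whenever several of them have their events stored with the same pair $(v,c)$, keep only one. This does not change the union of the events, so (i) and (ii) still hold, and at most $3n$ records remain.

Each round takes time $\Oh(n)$ if a vector is stored as its last entry and a pointer to its prefix. We return the vectors of the last round.
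\end{claimproof}

It remains to find switches whose values determine a color class. For $v\in V$ and $i\in[3]$, let $\beta_{v,i}$ be the bit of type $i$ represented by $v*t_i$. If $\{i,j,k\}=[3]$ and $\phi\in\Omega$, then Claim~\ref{cl:gate} gives
\begin{equation}\label{eq:class}
\phi(v)=k\quad\Longleftrightarrow\quad \phi(v*t_i)=j\ \text{ and }\ \phi(v*t_j)=i .
\end{equation}
So it is enough to learn the values of all these bits for two of the three types.

For all $v,v'\in V$ and $1\leq i<j\leq 3$, consider $\alpha=\beta_{v,i}$ and $\beta=\beta_{v',j}$. Use Claim~\ref{cl:switch} to compute a switch $\gamma^+$ between $\alpha$ and $\beta$, and a switch $\gamma^-$ between $\alpha$ and $-\beta$. For every $\phi\in\Omega$, the values of these two switches \emph{reveal} one of the two bits. Namely, let $\epsilon=\gamma^+(\phi)$.
\begin{itemize}
\item If $\gamma^-(\phi)=\epsilon$, then $\alpha(\phi)=\epsilon$. Otherwise we would have both $\beta(\phi)=\epsilon$ and $-\beta(\phi)=\epsilon$.
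\item If $\gamma^-(\phi)=-\epsilon$, then $\beta(\phi)=\epsilon$. Otherwise we would have both $\alpha(\phi)=\epsilon$ and $\alpha(\phi)=-\epsilon$.
\end{itemize}
Thus the vector of values of all these $\Oh(n^2)$ switches at $\phi$ leaves no two bits $\beta_{v,i}$ and $\beta_{v',j}$ with $i\neq j$ unrevealed. Hence there are two types for which all bits are revealed. By \eqref{eq:class}, a color class of $\phi$ can be computed from the vector alone, in time $\Oh(n^2)$.

We apply Claim~\ref{cl:patterns} to these switches and carry out this computation for each of the at most $3n$ resulting vectors. A vector that reveals two different values for one bit comes from no coloring, and we discard it. The sets obtained capture every $\phi\in\Omega$. Building the switches, listing the vectors, and computing the sets each take time $\Oh(n^3)$.
\end{proof}

We now show that Lemmas~\ref{lem:nbhd} and~\ref{lem:rich} together account for all colorings.

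\begin{proof}[Proof of Theorem~\ref{thm:structure}]
If $G$ is bipartite, then it is complete bipartite. Every coloring uses disjoint sets of colors on the two sides, so one of the sides is a color class. In this case we return the two sides.

Otherwise, breadth-first search finds an odd cycle of length at most 5. Every coloring uses all three colors on this cycle. So it suffices to go over the at most 60 ordered triples $(t_1,t_2,t_3)$ of distinct vertices of the cycle, and to capture for each triple all colorings that extend the precoloring $\psi_0\colon t_i\mapsto i$. Fix such a triple.

For each $k\in[3]$ we define a set $\cG_k$ of maps $N(t_k)\to[3]\setminus\{k\}$. For every test set $H$ and both orderings $(i,j)$ of $[3]\setminus\{k\}$, it contains the map
\[
\rho_{H,i,j}(v)=\begin{cases} i&\text{if } v\in H,\\ j&\text{if } v\notin H.\end{cases}
\]
Thus $|\cG_k|=\Oh(n^2)$. Apply Proposition~\ref{prop:prefix} to $\cG_k$, with $X=N(t_k)$ and all lists equal to $[3]\setminus\{k\}$. In time $\Oh(n^6)$ we get a set $\cP_k$ of $\Oh(n^3)$ precolorings. We add to $\cA$ all sets produced in the following branches.
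\begin{enumerate}[{B}1]
\item For each $k\in[3]$ and $\rho\in\cG_k$, apply Lemma~\ref{lem:nbhd} to the precoloring of $N[t_k]$ that extends $\rho$ by $t_k\mapsto k$.
\item For each $(\pi_1,\pi_2,\pi_3)\in\cP_1\times\cP_2\times\cP_3$ such that $\psi_0,\pi_1,\pi_2,\pi_3$ agree wherever their domains overlap, apply Lemma~\ref{lem:rich} to $\psi=\psi_0\cup\pi_1\cup\pi_2\cup\pi_3$.
\end{enumerate}

We must check that each $\psi$ in B2 is rich. The sets $S_i=\psi^{-1}(i)$ are nonempty, as $t_i\in S_i$. Let $H$ be a test set with $S_i\subseteq H$, let $j\neq i$, and let $k$ be the third color. By Proposition~\ref{prop:prefix}(a), some vertex $v$ has $\pi_k(v)\neq\rho_{H,i,j}(v)$, and both values lie in $\{i,j\}$. If $v\notin H$, then $\pi_k(v)=i$, contrary to $S_i\subseteq H$. So $v\in H$ and $\pi_k(v)=j$. Hence $H$ intersects $S_j$, as required.

Now let $\phi\in\Omega(\psi_0)$. For each $k$, the coloring $\phi$ avoids the color $k$ on $N(t_k)$. If $\phi|_{N(t_k)}\in\cG_k$ for some $k$, then $\phi$ is captured in B1. Otherwise, by Proposition~\ref{prop:prefix}(b), it extends some $\pi_k\in\cP_k$ for every $k$. These three precolorings and $\psi_0$ are restrictions of $\phi$, so they agree on overlaps, and $\phi$ is captured in B2.

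There are $\Oh(n^2)$ branches in B1, each giving $\Oh(n^2)$ sets in time $\Oh(n^4)$. There are $\Oh(n^9)$ branches in B2, each giving at most $3n$ sets in time $\Oh(n^3)$. In total we obtain $\Oh(n^{10})$ sets in time $\Oh(n^{12})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Given $(G,L)$, compute the family $\cA$ from Theorem~\ref{thm:structure}. For $A\in\cA$ and $i\in[3]$, a coloring $\phi$ that respects $L$ and has $\phi^{-1}(i)=A$ exists if and only if
\begin{itemize}
\item $A$ is independent and $i\in L(v)$ for all $v\in A$, and
\item every component of $G-A$ is bipartite, and at least one of its two proper colorings with the colors $[3]\setminus\{i\}$ respects $L$.
\end{itemize}
These conditions can be checked, and such a coloring found, in time $\Oh(n^2)$. Since $\cA$ captures all colorings, $(G,L)$ has a solution if and only if one of the $\Oh(n^{10})$ pairs $(A,i)$ passes the check.
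\end{proof}

\section{Extensions and open questions}\label{sec:ext}

Theorem~\ref{thm:structure} describes all colorings of a diameter-2 graph, so it applies beyond the decision problem.

\subsection{Weighted colorings}

Suppose that giving a vertex $v$ the color $c$ has a rational cost $\mathfrak w(v,c)$, and that we want a coloring of least total cost. If color 1 always costs one and the other colors cost nothing, we get \textsc{Independent Odd Cycle Transversal}: find a smallest independent set whose removal leaves a bipartite graph. As explained in~\cite[Section~5.2]{DPR}, the earlier algorithms do not handle costs because they end with a call to 2-\textsc{Sat}. Our algorithm for diameter 2 makes no such call.

\begin{corollary}
In graphs of diameter at most 2, a minimum-cost list 3-coloring can be found in polynomial time, if one exists. In particular, \textnormal{\textsc{Independent Odd Cycle Transversal}} is polynomial-time solvable in these graphs.
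\end{corollary}

\begin{proof}
For each pair $(A,i)$ that passes the check in the proof of Theorem~\ref{thm:main}, choose in every component of $G-A$ a cheapest of its at most two feasible colorings. Return the best result over all pairs.
\end{proof}

\subsection{Counting colorings}

\begin{corollary}
In graphs of diameter at most 2, the number of list 3-colorings can be computed in polynomial time.
\end{corollary}

\begin{proof}
Compute $\cA$ and remove repeated sets. For $i\in[3]$, let $\Gamma_i$ be the set of colorings $\phi$ that respect the lists and have $\phi^{-1}(i)\in\cA$. We need $|\Gamma_1\cup\Gamma_2\cup\Gamma_3|$.

If a pair $(A,i)$ passes the check in the proof of Theorem~\ref{thm:main}, then the number of solutions with $\phi^{-1}(i)=A$ is the product of the numbers of feasible colorings of the components of $G-A$. Summing over $A$ gives $|\Gamma_i|$. Two color classes determine a coloring, so for $i\neq j$ we can list $\Gamma_i\cap\Gamma_j$ by trying all pairs of members of $\cA$. This also yields $\Gamma_1\cap\Gamma_2\cap\Gamma_3$, and inclusion--exclusion finishes the computation.
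\end{proof}

\subsection{Remaining gaps}

We have not tried to optimize the exponents in Theorems~\ref{thm:main} and~\ref{thm:structure}. A factor of $n^9$ in both comes from making the precoloring rich, and it would be interesting to know how small the family $\cA$ can be. For diameter 3, a factor of $\log^3n$ in the exponent still separates Theorem~\ref{thm:diam3} from the lower bound of~\cite{MS}. We do not know whether the running time $2^{\Oh(\sqrt n)}$ can be achieved.

\end{document}
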